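# A NIELSEN–SCHREIER THEOREM FOR BERNOULLI EQUIVALENCE RELATIONS

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the ergodic subequivalence relations of the orbit relation of a Bernoulli action of a free group: two of them are isomorphic if and only if they have the same cost. Each is therefore either hyperfinite or stably orbit equivalent to a Bernoulli action of a free group. This answers a question of Bowen. It also determines, up to isomorphism, all intermediate subfactors of the associated Cartan inclusion.

## 0. Introduction.

Two probability measure preserving (p.m.p.) actions are *orbit equivalent* (OE) when their orbit relations are isomorphic. They are *stably* OE when this holds after restriction to sets of positive measure. An infinite amenable group has a single OE class of free ergodic actions ([Dy],[OW]), and every other infinite countable group has uncountably many ([GP],[Io2],[Ep]).

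Bernoulli actions enter the construction of such families in two ways. Popa ([Po]) and Ioana ([Io1]) used their *quotients* to treat weakly rigid groups and products $H\times K$ with $H$ non-amenable and $K$ infinite amenable. The general case uses their *subequivalence relations*, through the Gaboriau–Lyons theorem ([GL]). Chifan and Ioana ([CI]) proved that the non-hyperfinite ergodic subrelations of a Bernoulli relation are strongly ergodic. This leaves open which relations they are, and how many there are.

We solve this problem for free groups. By results of Bowen ([Bo2],[Bo3]), the orbit relation $\mathcal B_n$ of a Bernoulli action of $\mathbb F_n$, $2\le n\le\infty$, does not depend on the base, and for finite $n$ it is the amplification $\mathcal B_2^{1/(n-1)}$. The quotients $K^{\mathbb F_n}/K$ by compact groups ([MRV]) and the properly ergodic Markov chains ([Bo4]) give the same relations. In [Bo4, §1.1, Question 1], Bowen asked whether the non-hyperfinite ergodic subrelations of $\mathcal B_n$ are stably OE to Bernoulli actions of free groups.

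**Theorem.** *Let $2\le n\le\infty$ and let $\mathcal S\subset\mathcal B_n$ be an ergodic subequivalence relation of cost $c$.*

*(1) If $c=1$, then $\mathcal S$ is hyperfinite.*

*(2) If $1<c<\infty$, then $\mathcal S\simeq\mathcal B_2^{1/(c-1)}$.*

*(3) If $c=\infty$, then $\mathcal S\simeq\mathcal B_\infty$.*

*Every $c\in[1,\infty]$ occurs.*

Part (1) is known, as is the treeability of $\mathcal S$ ([Ga]). Treeability and cost alone are far from determining a relation, by [GP]. We make no assumption on the index of $\mathcal S$ or on the integrability of its generators.

**Corollary.** *(i) A free ergodic action of $\mathbb F_k$ whose orbits are contained in those of a Bernoulli action of $\mathbb F_n$ is OE to a Bernoulli action of $\mathbb F_k$.*

*(ii) A subfactor of $L(\mathbb Z\wr\mathbb F_n)$ which contains $L(\bigoplus_{\mathbb F_n}\mathbb Z)$ is hyperfinite, or is isomorphic to an amplification of $L(\mathbb Z\wr\mathbb F_2)$, or is isomorphic to $L(\mathbb Z\wr\mathbb F_\infty)$.*

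*(iii) Both $\mathcal B_\infty$ and $L(\mathbb Z\wr\mathbb F_\infty)$ have fundamental group $\mathbb R_+^*$.*

In Section 1 we encode a treeing by a hyperfinite relation on a space of half-edges, which we call a *linkage*. To each generator of this relation we attach a number $\varphi$, a variant of Bowen's $f$-invariant ([Bo1],[Bo5]). Section 2 contains estimates of $\varphi$. In Section 3 we show that all linkages with finite $\varphi$ are isomorphic. In Section 4 we exhaust an arbitrary subrelation by such linkages and pass to the limit.

Several ideas come from earlier work. Applying Dye's theorem along one generator is Bowen's method in [Bo2] and [Bo4]. The scheme of Section 3 is modeled on Ornstein's ([Or]), and bounding a Hamming distance by a relative entropy goes back to Marton ([Ma]). The completion to a finite cover in Section 4 is a measurable form of Stallings' proof of M. Hall's theorem ([St]).

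## 1. Linkages and the definition of $\varphi$.

*1.1. Results used.* We ignore null sets and identify finite partitions with finite-valued maps. We write $P\le P'$ if $P'$ refines $P$. The full group $[\mathcal S]$ carries the complete metric $d(g,h)=\mu(g\ne h)$. Besides classical ergodic theory and standard facts on hyperfiniteness ([KM]), we use the following.

(a) ([Dy]) Let $T,T'$ be ergodic automorphisms of non-atomic probability spaces, and let $q,q'$ be finite-valued maps with the same law. There is an OE $\Delta$ from $T$ to $T'$ with $q'\circ\Delta=q$. (The last condition is arranged by composing with an element of the full group.)

(b) ([Ga]) A treeing realizes the cost. For ergodic $\mathcal S$, $\operatorname{cost}(\mathcal S|A)-1=(\operatorname{cost}(\mathcal S)-1)/\mu(A)$.

(c) ([CI, Theorem 1]) A non-hyperfinite subrelation of $\mathcal B_2$ is ergodic on some invariant set of positive measure.

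(d) (Tucker-Drob; see [MT, Theorem 1.7],[Ts]) An ergodic locally countable p.m.p. graph has an ergodic hyperfinite spanning subgraph.

(e) ([RW, Theorem 2.6]) Let $a,a'$ be aperiodic ergodic automorphisms with the same orbits. Suppose the orbit cocycles are measurable with respect to an invariant $\sigma$-algebra $\mathcal W$. Then $h(a,P|\mathcal W)=h(a',P|\mathcal W)$ for all finite $P$.

(f) ([Bo1]) For a p.m.p. action of $\mathbb F_r=\langle s_1,\dots,s_r\rangle$, put
$$\Phi(\beta)=H(\beta)-\sum_kI(\beta;\beta\circ s_k),$$
where $I$ is mutual information. For a finite generating partition $\beta$, the number $f=\inf_n\Phi(\bigvee_{|g|\le n}\beta\circ g)$ does not depend on $\beta$. For the Bernoulli 2-shift, $f=\log2$.

*1.2. Linkages.* Let $(X,\mu)$ be a standard non-atomic measure space and let $\Omega=X\times\{0,1\}$. We call the second coordinate the *side*, and let $t$ be the involution which changes it. A *linkage* on $X$ is an ergodic hyperfinite measure preserving equivalence relation $E$ on $\Omega$. An *isomorphism* of linkages is a measure scaling isomorphism $X\to X'$ which carries $E$ to $E'$. For $U\subset X$ of positive measure, $E|U$ is the restriction of $E$ to $U\times\{0,1\}$.

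Our examples arise as follows. Let a free group act freely on a measure space $V$, preserving the measure. Let $\mathcal T$ be the space of oriented edges $(v,s_kv)$. Let $\mathcal H\subset\mathcal T$ generate an ergodic hyperfinite relation on $V$, and suppose $X=\mathcal T\setminus\mathcal H$ has positive measure. We regard $(x,0),(x,1)$ as the half-edges at the origin and the terminus of $x$. The *linkage of $(\mathcal T,\mathcal H)$* relates two half-edges when their vertices lie in the same $\mathcal H$-component.

*1.3. Free joinings.* Let $G=G_1*G_2$. Let $G_i\curvearrowright W_i$ be p.m.p. actions, with finite-valued maps $q$ on $W_1,W_2$ having the same law. Define a random family $(w_1(g),w_2(g))_{g\in G}$ satisfying $w_i(hg)=hw_i(g)$ for $h\in G_i$, as follows. Draw $w_1(e),w_2(e)$ relatively independently over $q$. If the leftmost letter of a reduced word $g$ is in $G_i$, then $w_i(g)$ is already determined. Draw $w_{3-i}(g)$ independently, conditioned to have the same value of $q$.

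The law of this family is shift invariant. We denote the resulting $G$-space by $W_1*_qW_2$ and put $\mathrm{pr}_i=w_i(e)$. A Markov chain on the Cayley tree is the free joining of its restrictions to the two factors. The co-induced action of $W_1$ is the case where $W_2$ is a point. The next lemma is essentially contained in [Bo2],[Bo4]; see also [MRV].

**1.4. Lemma.** *Let $\Delta_1:W_1\to W_1'$ be an OE of free $G_1$-actions which preserves $q$. There is an isomorphism $\Delta:W_1*_qW_2\to W_1'*_qW_2$ which commutes with $G_2$, maps $G_1$-orbits onto $G_1$-orbits, and satisfies $\mathrm{pr}_1\Delta=\Delta_1\mathrm{pr}_1$ and $\mathrm{pr}_2\Delta=\mathrm{pr}_2$.*

*Proof.* Identify $W_1'$ with $W_1$, so that the second action is $h*w=\eta(h,w)w$. On $W_1*_qW_2$, put $h*z=\eta(h,\mathrm{pr}_1z)z$ for $h\in G_1$, and keep the action of $G_2$.

By induction on length, $g*z=g_zz$, where $g\mapsto g_z$ is a bijection of $G$ which preserves the length and the factor containing each letter. On words of length $n$, this bijection depends only on the samples drawn at shorter words. Hence the family $(\mathrm{pr}_1(g*z),\mathrm{pr}_2(g*z))_g$ obeys the sampling rule of $W_1'*_qW_2$. The same construction with the inverse cocycle recovers $z$. ∎

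*1.5. Definition.* Let $E$ be a linkage with $\mu$ finite. Normalize $\mu$, and let $m$ be the corresponding probability measure on $\Omega$. A *generator* is an automorphism $a$ of $\Omega$ whose orbits are the $E$-classes. Partitions $P$ of $\Omega$ are finite and refine the side. We call $P$ *generating* if its translates under $\langle a,t\rangle$ generate the $\sigma$-algebra. With $P^i(x)=P(x,i)$, put
$$F(P)=H(P\circ a|P)-\tfrac12I(P^0;P^1),\qquad F_*(P)=h(a,P)-\tfrac12I(P^0;P^1),$$
$$\varphi(a)=\inf\{F(P):P\text{ generating}\}.$$
The generator $a$ is *tame* if it has a generating partition and $\varphi(a)>-\infty$. A linkage is *tame* if it has a tame generator.

A *labeling* is a finite-valued map $Q$ on $X$. It gives the partition $\tilde Q(x,i)=(Q(x),i)$, and is called generating if $\tilde Q$ is. List the four elements of $\{0,1\}\times\{\pm1\}$ periodically as $(i_j,\sigma_j)$. The *splittings* of $Q$ are
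$$Q_0=Q,\qquad Q_{j+1}(x)=\big(Q_j(x),\tilde Q_j(a^{\sigma_j}(x,i_j))\big).$$
Every translate of $\tilde Q$ is a function of some $\tilde Q_j$.

**1.6. Lemma.** *(i) If $P\le P'$, then $F(P')\le F(P)+H(P'|P)$. If also $P'\le P\vee P\circ g$ for some $g\in\{a,a^{-1},t\}$, then $F(P')\le F(P)$.*

*(ii) If $P_0$ is generating, then $\varphi(a)=\inf_{P\ge P_0}F(P)=\inf_{P\ge P_0}F_*(P)$.*

*(iii) If $Q$ is a generating labeling, then $F(\tilde Q_j)$ decreases to $\varphi(a)$.*

*Proof.* We adapt the argument of [Bo1].

(i) We have $H(P'\vee P'\circ a)\le H(P\vee P\circ a)+2H(P'|P)$, and mutual information increases under refinement. This gives the first assertion. If $g=a^{\pm1}$, one of $P'$ and $P'\circ a$ is coarser than $P\vee P\circ a$, so the factor 2 can be dropped. If $g=t$, then $P'^0\vee P'^1=P^0\vee P^1$, so $\frac12I$ increases by exactly $H(P'|P)$.

(ii) Let $P$ be generating and let $P_k$ be the join of its translates by words of length at most $k$. By (i), $F(P_k\vee P_0)\le F(P)+H(P_0|P_k)$, and the last term tends to 0. This proves the first equality. For the second, note that $F_*\le F$ and $\limsup_\ell F(\bigvee_{i=0}^\ell P\circ a^i)\le F_*(P)$.

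(iii) Monotonicity follows from (i). Any $P\ge\tilde Q$ can be approximated by partitions $P'$ with the same alphabet such that $\tilde Q\le P'\le\tilde Q_j$ for some $j$. Then $F(P')$ approximates $F(P)$. Applying (i) along the chain $P'\vee\tilde Q_i$, $0\le i\le j$, gives $F(\tilde Q_j)\le F(P')$. ∎

## 2. Estimates of $\varphi$.

*2.1. Pair laws.* Fix a tame generator $a$ and a generating labeling $Q$. The *pair law at level $j$* is the law $\pi_j$ of $(\tilde Q_j,\tilde Q_j\circ a)$. For any law $\rho$ with the same two marginals as $\pi_j$, put
$$F(\rho)=H(\rho)-H(\tilde Q_j)-\tfrac12H(Q_j).$$
Then $F(\pi_j)=F(\tilde Q_j)$, so $D_j(a):=F(\pi_j)-\varphi(a)$ decreases to 0.

We define an extension $\pi_j^+$ of $\pi_j$ to level $j+1$. Suppose $\sigma_j=1$; in the other case, reverse time. Let $k(\xi|\zeta)$ be the transition probability of $\pi_j$ from the letter $(\zeta,i_j)$ to the letter $\xi$. Run the stationary Markov chain with pair law $\pi_j$, and append a coordinate $\xi$ to each letter $(\zeta,s)$. If $s=i_j$, let $\xi$ be the next letter. Otherwise draw it independently from $k(\cdot|\zeta)$. The result is an ergodic Markov chain, and $\pi_j^+$ is its pair law. Explicitly,
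$$\pi_j^+\big((\zeta,\xi,s),(\zeta',\xi',s')\big)=\pi_j\big((\zeta,s),(\zeta',s')\big)\,k(\xi'|\zeta')\cdot\begin{cases}1_{\xi=(\zeta',s')},&s=i_j,\\ k(\xi|\zeta),&s\ne i_j.\end{cases}$$
The laws $\pi_j^+$ and $\pi_{j+1}$ have the same marginals, and both project to $\pi_j$. Integrating the logarithm of each factor gives
$$-\int\log\pi_j^+(\tilde Q_{j+1},\tilde Q_{j+1}\circ a)\,dm=H(\pi_j)+\tfrac32H(Q_{j+1}|Q_j)=H(\pi_j^+).\tag{2.1}$$
Therefore, with $L_j=\pi_{j+1}/\pi_j^+$,
$$F(\pi_j^+)=F(\pi_j),\qquad\int\log L_j\,d\pi_{j+1}=F(\pi_j)-F(\pi_{j+1}).\tag{2.2}$$

The point of the next estimate is that it does not depend on the number of levels.

**2.2. Lemma.** *Let $D_n(a)\le\varepsilon$, $N>n$ and $0<\kappa<1$. Outside a set of $\pi_N$-measure at most $12\varepsilon/\kappa^2$,*
$$\prod_{j=i}^{N-1}L_j\le(1-\kappa)^{-1}\quad\text{for all }n\le i<N.$$

*Proof.* Under $\pi_N$, the sequence $Z_i=\prod_{j=n}^{i-1}L_j^{-1}$ is a supermartingale for the filtration by levels, because $\pi_j^+$ projects to $\pi_j$. So $-\log Z_i$ is a submartingale, and $\mathbb E(-\log Z_N)\le\varepsilon$ by (2.2).

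Let $\tau$ be the first $i$ with $|\log Z_i|>\kappa/2$, or $N$ if there is none. Optional stopping gives $\mathbb E(Z_\tau-1-\log Z_\tau)\le\varepsilon$. The integrand is non-negative, and it is at least $\kappa^2/12$ when $|\log Z_\tau|>\kappa/2$. Off this event, $Z_i/Z_N\le e^\kappa\le(1-\kappa)^{-1}$ for all $i$. ∎

**2.3. Lemma.** *Let $P$ be a generating partition for $a$. Assume that the process $(W,T)$ of $P$ under $a$ is non-atomic, and let $p:\Omega\to W$ be the factor map. Let $\Delta$ be an OE from $(W,T)$ to a finite-valued process $(W',T')$. Let $P'(\omega)$ be the zero coordinate of $\Delta p(\omega)$, and assume that $P'$ refines the side.*

*Then $E$ has a generator $a'$ with $\Delta p\circ a'=T'\circ\Delta p$. The partition $P'$ is generating for $a'$, and*
$$\varphi(a')-h(T')=\varphi(a)-h(T).$$
*Moreover, $a'\omega=a\omega$ whenever $\Delta T=T'\Delta$ at $p(\omega)$.*

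*Proof.* Write $\Delta^{-1}T'\Delta z=T^{n(z)}z$ and put $a'\omega=a^{n(p\omega)}\omega$. Since $T$ is aperiodic, $p$ is bijective on orbits, so $a'$ is a generator. The $\sigma$-algebra $\mathcal W$ of $p$ is generated by $P$ under $a$ and by $P'$ under $a'$. Both orbit cocycles are $\mathcal W$-measurable. Hence a $\sigma$-algebra containing $\mathcal W$ is $a$-invariant if and only if it is $a'$-invariant, and $P'$ is generating for $a'$.

For $P''\ge P\vee P'$, 1.1(e) gives $h(a,P'')-h(T)=h(a',P'')-h(T')$. Now apply Lemma 1.6(ii) with $P_0=P\vee P'$. ∎

For *bounded* orbit equivalences, the $f$-invariant does not change at all ([BL]). The changes of generator used below are in general unbounded.

**2.4. Proposition.** *Let $\mathbb F_r\curvearrowright(Y,\nu)$, $2\le r<\infty$, be a free p.m.p. action with a finite generating partition $\alpha$ and with $f>-\infty$. Let $\mathcal H\subset\mathcal T$ generate an ergodic hyperfinite relation on $Y$. Then the linkage of $(\mathcal T,\mathcal H)$ is tame.*

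*Proof.* The measures of $\mathcal H$ and $X=\mathcal T\setminus\mathcal H$ are $1$ and $r-1$. Write $\mathcal H$ as an increasing union of subforests $\mathcal H_n$, each with components of bounded size, such that $\mathcal H\setminus\mathcal H_n$ has measure at most $2^{-n}$. Let $\alpha_n(y)$ record $\alpha(y)$ and, for each edge at $y$, which of the sets $\mathcal H_1,\dots,\mathcal H_n,\mathcal H$ contain it. Then $C=\sup_nH(\alpha_n)<\infty$.

Order the half-edges of $X$ attached to each $\mathcal H_n$-component, by a rule which depends only on the $\alpha_n$-labeled component. Do this inductively, by concatenating the orders on the $\mathcal H_{n-1}$-components. In the limit each $E$-class is linearly ordered, with finitely many points between any two. The set of first or last elements is null, since it meets each class in at most two points. The successor map $a$ is thus a generator.

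Let $P$ be a partition of $\Omega$. The *type* $\tau$ of an $\mathcal H_n$-component is its shape in the Cayley tree up to translation, together with the $\alpha_n$-labels of its vertices and the $P$-labels of its half-edges. Let $\beta_n(y)$ record the type of the component of $y$ and the position of $y$ in it. The $|\tau|$ cells of $\beta_n$ of type $\tau$ have a common measure $p(\tau)$. Put
$$B_n=-\sum_\tau p(\tau)\log p(\tau),\qquad d_n=\sum_\tau p(\tau).$$
Since the $\mathcal H$-components are infinite, $d_n\to0$.

*Claim 1.* $\limsup_nB_n\le C+2(r-1)h(a,P)$.

For weights $w$ of total mass at most 1, we have $B_n\le-\sum p(\tau)\log w(\tau)-d_n\log d_n$. Fix $\ell$ and take $w=w_1w_2$. Here $w_1(\tau)$ is the product of the probabilities of the $\alpha_n$-labels of the vertices of $\tau$. The weight $w_2(\tau)$ is the probability of the word of $P$-labels, read in the order above, when the first $\ell$ letters are uniform and each later letter has the law of $P\circ a^\ell$ given $P,\dots,P\circ a^{\ell-1}$.

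The $\alpha_n$-labels determine the shape by exploration from any vertex, so $\sum w\le1$. The half-edges have total mass $2(r-1)$. Hence
$$B_n\le C+2(r-1)H\Big(P\circ a^\ell\,\Big|\bigvee_{0\le i<\ell}P\circ a^i\Big)+d_n\ell\log|P|-d_n\log d_n.$$
Let $n\to\infty$ and then $\ell\to\infty$.

*Claim 2.* $f\le B_n-(r-1)\big(I(P^0;P^1)-\log r\big)$.

We have $f\le\Phi(\beta_n)$ and $H(\beta_n)=-\sum|\tau|p(\tau)\log p(\tau)$. Write $\sum_kI(\beta_n;\beta_n\circ s_k)$ as the integral of the logarithmic density over the edges $(y,s_ky)$. Along an edge of $\mathcal H_n$, the two values of $\beta_n$ determine each other. These edges therefore contribute $-\sum(|\tau|-1)p(\tau)\log p(\tau)$.

Now let $Y_k$ be the set of origins of the $s_k$-edges in $\mathcal H\setminus\mathcal H_n$, or of those in $X$. Both $Y_k$ and $s_kY_k$ are unions of cells of $\beta_n$. So these edges contribute
$$\nu(Y_k)\big(I(\beta_n;\beta_n\circ s_k\,|\,Y_k)-\log\nu(Y_k)\big)\ge0.$$
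On $X$, the two values of $\beta_n$ determine $P^0$ and $P^1$ respectively. The total contribution of $X$ is thus at least $(r-1)I(P^0;P^1|k)\ge(r-1)(I(P^0;P^1)-\log r)$. This proves the claim.

The two claims bound $F_*(P)$ from below, uniformly in $P$. It remains to find a generating partition. Take $P$ to be the side. It adds no information to the types, so the weight $w_1$ alone gives $B_n\le C+1$. Let $\gamma_n(\omega)$ record the type of the $\mathcal H_n$-component at $\omega$ and the position of $\omega$ in it. The half-edges of a component form an $a$-interval. Inducing on the first points of these intervals, Abramov's formula gives $h(a,\gamma_n)\le B_n$.

The $\gamma_n$ increase, so the $a$-factor they generate has finite entropy. By Krieger's theorem it is generated by a finite partition. This factor determines the whole $\alpha$-labeled $\mathcal H$-component at $\omega$, and the positions of all the $a^i\omega$ in it. Using $t$ to cross the edges of $X$, we recover the $\alpha$-labeled $\mathbb F_r$-orbit, and hence $\omega$. ∎

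*2.5. Remark.* The hypothesis on $Y$ holds for every finite extension $Y=Z\times\{1,\dots,k\}$ of the Bernoulli 2-shift $Z$. Indeed, let $\xi$ be a finite generating partition of $Z$ which determines the $\mathrm{Sym}(k)$-valued cocycle on the generators and their inverses. Let $\iota$ be the second coordinate and let $\alpha=\xi\vee\iota$. The join of the translates of $\alpha$ over a subtree containing $e$ is the corresponding join for $\xi$, joined with the independent variable $\iota$. By 1.1(f), $f(Y)=\log2-(r-1)\log k$.

## 3. Main technical result.

**3.1. Theorem.** *Any two tame linkages are isomorphic. Given labelings of the two linkages with the same law, the isomorphism can be chosen to carry one to the other.*

We first prove a form of Dye's theorem which keeps prescribed edges.

**3.2. Lemma.** *Let $(W,T,q)$ and $(W',T',q')$ be as in 1.1(a). Let $c,c'$ be maps from $W,W'$ to a finite set with a distinguished element $*$. For a word $w=(q_0,c_0,q_1,\dots,c_{k-1},q_k)$, let $\Pr(w)$ be the probability that $q\circ T^i=q_i$ and $c\circ T^i=c_i$ for all the indicated $i$. Define $\Pr'(w)$ likewise. Fix $\ell\ge2$, and put $\eta=\sum_w|\Pr(w)-\Pr'(w)|$, summed over the words with $k<\ell$ which contain no $*$.*

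*Then there is an OE $\Delta:W\to W'$ with $q'\Delta=q$ such that, for all $z$ outside an exceptional set of measure at most $2/\ell+4\ell\eta$,*
$$c'(\Delta z)=c(z),\qquad\text{and}\qquad\Delta Tz=T'\Delta z\ \text{ if }c(z)\ne*.$$

*Proof.* In each system choose a Rokhlin tower of height $\ell$ and measure $1-1/\ell$, whose base is independent of the $(q,c)$-name of length $\ell$. Cut the columns after each point marked $*$. The *type* of a resulting piece is its word together with its starting height.

The initial points of the pieces of a given type have measure equal to that of the base times an inclusion–exclusion sum. This sum involves the probabilities of the word and of its $*$-free extensions by one step to the left, to the right, or both. Extensions that leave the column are omitted. For each height, these measures in the two systems thus differ by at most $4\eta/\ell$ in total. There are $\ell$ heights, and a piece has at most $\ell$ points. So after discarding pieces of total measure at most $4\ell\eta$ from each system, the types have equal measures.

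Declare each discarded point, and each point outside the tower, to be a singleton piece whose type is its value of $q$ or $q'$. These types also have equal measures, because $q$ and $q'$ have the same law. Apply 1.1(a) to the transformations induced on the sets of initial points, partitioned by type, and extend along the pieces. The conclusion holds at all points of undiscarded pieces below the top of the tower. ∎

**3.3. Lemma.** *Let $a,b$ be tame generators of $E,E'$, with generating labelings $Q,Q'$ and pair laws $\pi_j,\pi_j'$. Assume that $\pi_n=\pi_n'$ and $D_n(a),D_n(b)\le\varepsilon$, where $\varepsilon>0$. Then, for all large $N$ and all $\delta>0$, there is a tame generator $a'$ of $E$ such that $Q$ is generating for $a'$, its pair law at level $N$ is $\pi_N'$, and*
$$D_N(a')\le\delta,\qquad d(a,a')\le27\varepsilon^{1/3}.$$

*Proof.* Put $\kappa=\varepsilon^{1/3}$ if $\varepsilon<1$. Otherwise the distance bound is trivial, and we put $\kappa=1/2$. Since $h(b,\tilde Q_N')\ge\varphi(b)+\frac12H(Q_N')\to\infty$, we may take $N>n$ so large that this entropy is positive. Let $M>n$ be such that $h(a,\tilde Q_M)>0$ and $\delta_0:=D_M(a)\le\delta$. We will enlarge $M$ in Step 3.

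We remove the correlations of $a$ one level at a time, from $M$ down to $n$. We then insert those of $b$, from $n$ up to $N$. Simply adding up the distances moved would give a bound depending on $M$ and $N$. To avoid this, we carry an auxiliary label $u$ which confines all the changes to one small set.

*Step 1. The moves.* Let $\rho$ be the pair law of an ergodic Markov chain at level $j$, and let $\mathcal U$ be a finite partition of $[0,1]$ into intervals. Denote by $[\rho,\mathcal U]$ the product of this chain with the i.i.d. process whose letters are the cells of $\mathcal U$, weighted by length. It is ergodic, with entropy
$$h[\rho,\mathcal U]=F(\rho)+H(\mathcal U)+\tfrac12H(Q_j).$$

A *move at level $j$ from $(\rho,\mathcal U)$ to $(\rho',\mathcal U')$* starts with a generator, still denoted $a$, and a map $u:\Omega\to\mathcal U$ such that $\tilde Q_j\vee u$ is generating. It applies Lemma 2.3 to an OE from the process of $(\tilde Q_j,u)$ to $[\rho',\mathcal U']$ which preserves the first coordinate. Thus $Q_j$ is unchanged, while $a$ and $u$ are replaced. The process $[\rho,\mathcal U]$ serves as a model for the old process. We make the following moves.

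(A) At level $M$, move from $\pi_M$ with the trivial partition to $\pi_M$ with a non-trivial one.

(B) For $j=M-1,\dots,n$, move at level $j+1$ from $\pi_{j+1}$ to $\pi_j^+$. Then forget the last coordinate of $Q_{j+1}$.

(C) For $j=n,\dots,N-1$, form $Q_{j+1}$ from $Q_j$ using the current generator. Then move at level $j+1$ from $(\pi_j')^+$ to $\pi_{j+1}'$.

(D) At level $N$, move from $\pi_N'$ with the current partition to $\pi_N'$ with the trivial one.

The intermediate partitions are non-trivial and will be chosen in Step 3. All the processes involved are non-atomic. The marginals match in (C), because the law of $Q_{j+1}$ is determined by the pair law at level $j$.

The identities defining the splittings $Q_1,\dots,Q_j$ are conditions on the pair $(\tilde Q_j,\tilde Q_j\circ a)$. They hold on the support of every target law. So after each move our labelings are still the splittings of $Q$, and $\tilde Q\vee u$ is generating.

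Before each move (B) or (D), the old process is exactly its model, by the construction of $\pi_j^+$. Before every move we have
$$-\int\log\big(\rho(\tilde Q_j\circ a\,|\,\tilde Q_j)\,|u|\big)\,dm=h[\rho,\mathcal U].\tag{3.1}$$
For (C) this follows from (2.1), and in the other cases it is immediate.

*Step 2. Entropy.* We claim that before each move
$$F(\rho)+H(\mathcal U)-\varphi(a)\le\delta_0.\tag{3.2}$$
This holds initially. By (3.1), $h(a,\tilde Q_j\vee u)\le h[\rho,\mathcal U]$. So by Lemma 2.3 a move increases $\varphi$ by at least $h[\rho',\mathcal U']-h[\rho,\mathcal U]$. Thus (3.2) holds after the move, for $(\rho',\mathcal U')$. By (2.2), it survives the changes of level. This proves the claim. It also shows that the final generator $a'$ is tame and has $D_N(a')\le\delta_0$.

Lemma 1.6(ii) and (3.2) give
$$h(a,\tilde Q_j\vee u)\ge\varphi(a)+\tfrac12H(Q_j)\ge h[\rho,\mathcal U]-\delta_0.$$
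A word $(q_0,u_0,\dots,u_{k-1},q_k)$ of the old process has entropy at least $H(\tilde Q_j)+k\,h(a,\tilde Q_j\vee u)$. By (3.1), its relative entropy with respect to the model is therefore at most $k\delta_0$. By Pinsker's inequality, the $\ell^1$-distance between the two laws is at most $\sqrt{2k\delta_0}$.

*Step 3. Choice of the orbit equivalences.* We obtain them from Lemma 3.2. For (A) and (D), let $c,c'$ be the same constant, different from $*$.

For a move (B) or (C), and a pair $e$ of letters, put $R(e)=\rho(e)/\rho'(e)\in[0,\infty]$. Choose the intermediate partitions so that each has $1-\kappa$ as an endpoint and, whenever $0<R(e)<\infty$:

- for each $J\in\mathcal U$, the interval $R(e)J$ lies in a cell of $\mathcal U'$ or in $[1,\infty)$;
- $R(e)$ is not an interior point of a cell of $\mathcal U'$.

This is possible by working backwards from the last move.

On the old process, with $e=(q_0,q_1)$, let $c$ be the cell of $\mathcal U'$ containing $R(e)u_0$, or $*$ if there is none. On $[\rho',\mathcal U']$, let $c'=u_0$ if $u_0\subset[0,R(e)]$, and let $c'=*$ otherwise.

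In both $[\rho,\mathcal U]$ and $[\rho',\mathcal U']$, the pair $e$ occurs with mark $J\ne*$ with probability $\rho'(e)|J|\,1_{J\subset[0,R(e)]}$. Both processes are Markov and have the same $q$-marginal. Hence they give equal probabilities to all $*$-free words.

So $\eta=0$ for the moves (B) and (D). We make their exceptional sets have total measure at most $\kappa/2$. For the $N-n+1$ moves (A) and (C), Step 2 gives $\eta\le\ell\sqrt{2\ell\delta_0}$. Choose $\ell$ large, and then $M$ large, so that their exceptional sets also have total measure at most $\kappa/2$.

*Step 4. The distance.* Let $\omega$ lie outside all the exceptional sets, pulled back to $\Omega$. The moves (A) and (D) do not change the successor of $\omega$.

Just after (A), the pair at level $M$ has law $\pi_M$. By Lemma 2.2, outside a set of measure $\kappa+12\varepsilon/\kappa^2=13\kappa$, we have $u(\omega)\subset[0,1-\kappa]$ and $L_{M-1}\cdots L_i\le(1-\kappa)^{-1}$ for all $i\ge n$. Take an interior point $v$ of $u(\omega)$. The numbers $vL_{M-1}\cdots L_i$ are less than 1, and $R=L_j$ in (B). By induction, each move (B) has $c\ne*$ at $\omega$ and keeps its successor, and the new cell $u(\omega)$ contains the next of these numbers.

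For (C) we argue backwards. Just before (D), the pair at level $N$ has law $\pi_N'$. Apply Lemma 2.2 to $b$, with ratios $L_j'$. Outside a set of measure $13\kappa$, we have $u(\omega)\subset[0,1-\kappa]$ and $(1-\kappa)L_{N-1}'\cdots L_i'\le1$ for all $i\ge n$. Suppose that after the move at level $j+1$, the point $\omega$ has its final successor and
$$u(\omega)\subset[0,(1-\kappa)L_{N-1}'\cdots L_{j+1}'].$$
The right endpoint is at most $1/L_j'=R$. So $c'\ne*$, and this move kept the successor. Since $c=c'$, the previous cell was contained in $L_j'\,u(\omega)$. This continues the induction.

Altogether, $d(a,a')\le\kappa+26\kappa$. ∎

*Proof of Theorem 3.1.* Choose tame generators $a,b$ of $E,E'$ and generating labelings $Q,Q'$ which refine the given labelings. After splitting, we may assume that $\tilde Q,\tilde Q'$ have positive entropy under $a,b$. Let $\lambda$ be a coupling of the laws of $Q$ and $Q'$ under which the given labelings agree.

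To each letter of side 0 in the process of $\tilde Q$, append a letter $v$ drawn independently from $\lambda(\cdot|Q)$. By 1.1(a) and Lemma 2.3, we can change $a$ so that this enlarged process is realized on $\Omega$, with $Q$ unchanged. The labeling $x\mapsto(Q(x),v(x,0))$ is generating and has law $\lambda$. A second change makes its process on $\Omega$ i.i.d. Do the same for $b$. The generators remain tame. We may thus assume that $\pi_0=\pi_0'$, and it suffices to find an isomorphism carrying $Q$ to $Q'$.

Apply Lemma 3.3 alternately to $a$ and to $b$. When $a$ is about to be changed, $b$ is known. We may choose any $\varepsilon'>0$ depending on $b$, take $N$ with $D_N(b)\le\varepsilon'$, and take $\delta=\varepsilon'$. The next application, with $n=N$, then changes $b$ by at most $27\varepsilon'^{1/3}$. The same holds with the roles reversed. So, apart from the first, every change of a generator can be made smaller than any bound prescribed in terms of that generator and its predecessors.

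The generators of $E$ for which $Q$ is generating form a $G_\delta$ subset of $[E]$. Indeed, it is an open condition that a fixed generator agree, off a set of measure less than $1/k$, pointwise with some power of $a$. It is also an open condition that a fixed set be within less than $1/k$ of the algebra generated by the translates of $\tilde Q$. The same applies to $E'$.

We can therefore make the two sequences converge to generators $a_\infty,b_\infty$ for which $Q,Q'$ are generating. Their pair laws agree at all levels. Hence the processes of $\tilde Q$ under $(a_\infty,t)$ and of $\tilde Q'$ under $(b_\infty,t)$, indexed by $\mathbb Z*\mathbb Z/2$, have the same law. The resulting conjugacy commutes with $t$ and preserves the sides and the labels. It is the required isomorphism. ∎

**3.4. Corollary.** *If $E$ is tame and $\mu(U)>0$, then $E|U$ is tame.*

*Proof.* For a finite probability space $B$, let $W$ be the i.i.d. $\mathbb Z$-process with alphabet $B\times\{0,1\}$. Let $\mathbb Z/2$ act on this alphabet by changing the side. Form the free joining $\Omega_B$ of these two actions over the alphabet. The generator $a$ of $\mathbb Z$ acts on $\Omega_B$ as a Bernoulli shift, so it defines a linkage $E_B$.

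The $B$-coordinate $Q$ is a generating labeling. Each $\tilde Q_j$ records the labels on a subtree containing the given vertex, so its process is a Markov chain on the Cayley tree. Thus $\pi_{j+1}=\pi_j^+$, and $E_B$ is tame by (2.2).

By Theorem 3.1 we may assume that $E=E_B$, where $B$ has two points and $U$ is a cell of $Q$. Let $a_U$ be the transformation induced on $U\times\{0,1\}$. Let $W'$ be its factor which records the labeled $a$-orbit of $\omega$, together with all the samples drawn beyond the half-edges of that orbit lying outside $U\times\{0,1\}$. The remaining half-edges lead to independent samples of $W'$, conditioned only on the side. So $U\times\{0,1\}$, with $a_U$ and $t$, is the free joining of $W'$ and $\{0,1\}$ over the side.

The system $W'$ is ergodic and non-atomic. By 1.1(a) and Lemma 1.4, $E|U$ is isomorphic to $E_B$ with $B$ a point. ∎

## 4. Classification of the subrelations.

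The following lemma will allow us to pass to increasing unions. We write $\mathcal R_G$ for the orbit relation of a group $G$.

**4.1. Lemma.** *Let $\Lambda$ be a non-trivial free factor of a finitely generated free group $G$, and let $Z=(\{0,1\}^{\mathbb N})^G$. For every automorphism $\theta$ of $(Z,\mathcal R_\Lambda)$, there are automorphisms $\theta_k$ of $(Z,\mathcal R_G)$ such that $\theta_k\to\theta$ weakly and*
$$d(\theta_kg\theta_k^{-1},\theta g\theta^{-1})\to0\quad\text{for all }g\in[\mathcal R_\Lambda].$$

*Proof.* By induction and a diagonal argument, we may assume that $G=\Lambda*\langle s\rangle$. Let $q$ record the first $k$ binary digits of the coordinates in the ball of radius $k$. The $q$-process is a Markov chain on the Cayley tree. So $Z=W_1*_qW_2$, where $W_2$ is the $\langle s\rangle$-factor generated by $q$, and $W_1$ is the $\Lambda$-factor generated by $q$ and by the remaining digits at $e$.

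By 1.1(a) and Lemma 1.4, applied to the factor $\langle s\rangle$, we can replace $W_2$ by the i.i.d. process with marginal $q$. The free joining then becomes the co-induced action of $W_1$.

Both $W_1$ and $Z$ are, as $\Lambda$-spaces, the product of the factor generated by $q$ with a Bernoulli shift with non-atomic base. So they are isomorphic by a map preserving $q$. We obtain a $\Lambda$-equivariant OE $\Delta_k$ from $G\curvearrowright Z$ to the action $G\curvearrowright\tilde Z$ co-induced from $\Lambda\curvearrowright Z$. The measure preserving maps $p_k=\mathrm{pr}_1\Delta_k:Z\to Z$ satisfy $q\circ p_k=q$, so they converge to the identity.

By Lemma 1.4, $\theta$ lifts to an automorphism $\tilde\theta$ of $(\tilde Z,\mathcal R_G)$ which preserves $\mathcal R_\Lambda$. Put $\theta_k=\Delta_k^{-1}\tilde\theta\Delta_k$. Then $p_k\theta_k=\theta p_k$, so $\theta_k\to\theta$ weakly. For $g\in\Lambda$, write $\theta g\theta^{-1}z=w(z)z$ with $w(z)\in\Lambda$. Then $\theta_kg\theta_k^{-1}z=w(p_kz)z$, and $w\circ p_k\to w$ in measure. This proves the assertion for $g\in\Lambda$. Cutting into pieces gives it for all $g\in[\mathcal R_\Lambda]$. ∎

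**4.2. Theorem.** *Let $\mathcal S\subset\mathcal B_2|A$ and $\mathcal S'\subset\mathcal B_2|A'$ be ergodic subrelations on sets of positive measure. If they have the same cost for the normalized measures, then they are isomorphic.*

*Proof.* Suppose that $\mathcal S$ is not hyperfinite. We will see that its cost then exceeds 1, so the case of cost 1 is Dye's theorem.

Realize $\mathcal B_2$ on $Z=\{0,1\}^{\mathbb F_2}$. Let $V$ be the space of pairs $(z,C)$, where $C$ is an $\mathcal S$-class contained in the orbit of $z$. The group acts freely by $g(z,C)=(gz,C)$. Enumerating these classes measurably ([FSZ]), we identify $V$ with $Z\times I$, where $I$ is an initial segment of the positive integers. The action is given by a $\mathrm{Sym}(I)$-valued cocycle, and it preserves the product with counting measure.

The map $z\mapsto(z,[z]_{\mathcal S})$ identifies $A$ with a complete section of $V$, and $\mathcal S$ with the restriction of the orbit relation. In particular $V$ is ergodic. We scale the measure so that $A$ has measure 1. Let $V_j=Z\times\{i\in I:i\le j\}$. Let $\mathcal T$ be the treeing of $V$, and let $\mathcal T_j$ be the set of its edges with both ends in $V_j$.

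The relations generated by $\mathcal T_j$, restricted to $A\cap V_j$, are subrelations of $\mathcal B_2$ which increase to $\mathcal S$. One of them, say for $j=k$, is not hyperfinite. By 1.1(c), $\mathcal T_k$ is ergodic on some $\mathcal T_k$-invariant set $O_k\subset V_k$ of positive measure. By 1.1(d), it has an ergodic hyperfinite spanning subforest on $O_k$.

For $j>k$, let $O_j$ be the $\mathcal T_j$-saturation of $O_k$. These sets increase to $V$. For each point of $O_{j+1}\setminus O_j$, add to the subforest one edge of $\mathcal T_{j+1}$ leading closer to $O_j$. We obtain a subforest $\mathcal H\subset\mathcal T$, each of whose components contains exactly one of the original components. It generates an ergodic hyperfinite relation on $V$.

Let $E$ be the linkage of $(\mathcal T,\mathcal H)$, on $X=\mathcal T\setminus\mathcal H$. Let $X_j$ be the set of edges of $X$ with both ends in $O_j$. The $X_j$ have finite measure and increase to $X$. Since $\mathcal S$ is not hyperfinite, $\mu(X)>0$.

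*Claim 1. If $U\subset X_j$ has positive measure, then $E|U$ is tame.*

Over each $z\in Z$, the edges of $\mathcal T_j$ labeled by a given generator define a partial permutation of $\{i\in I:i\le j\}$. Extend these measurably to permutations. This gives a new action of $\mathbb F_2$ on $V_j$ which extends $Z$ and whose treeing contains $\mathcal T_j$. The saturation $Y$ of $O_j$ under this action is ergodic. So it is a finite extension of $Z$ of constant degree.

Extend $\mathcal H|O_j$ to $Y$ by adding, at each point outside $O_j$, one edge leading closer to $O_j$. The resulting linkage is tame, by Proposition 2.4 and Remark 2.5. The added edges join no two components of $\mathcal H|O_j$, so its restriction to $U$ is $E|U$. Corollary 3.4 proves the claim.

For $U\subset X$, let $\mathcal S_U$ be the restriction to $A$ of the relation generated by $\mathcal H\cup U$. Slide the ends of the edges of $U$ into $A$ along $\mathcal H$-components. Together with a generator of $\mathcal S_\emptyset$, these edges form a treeing of $\mathcal S_U$. Thus
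$$\operatorname{cost}(\mathcal S_U)=1+\mu(U),\qquad\operatorname{cost}(\mathcal S)=1+\mu(X)>1.$$

Fix positive rationals $r_n$ increasing strictly to $\operatorname{cost}(\mathcal S)-1$. Choose sets $U_n$ of measure $r_n$ which increase to $X$, each contained in some $X_j$. The ergodic relations $\mathcal S_n=\mathcal S_{U_n}$ increase to $\mathcal S$.

*Claim 2. Let $d$ be a common denominator of $r_n,r_{n+1},r_{n+2}$. The restriction of $\mathcal S_n\subset\mathcal S_{n+1}$ to any set of measure $1/d$ is isomorphic to the inclusion $\mathcal R_\Lambda\subset\mathcal R_G$ of Lemma 4.1, where $\Lambda$ and $G$ have ranks $1+dr_n$ and $1+dr_{n+1}$.*

Let $N=dr_{n+2}$. Consider the Bernoulli 2-shift of $\langle s_0,\dots,s_N\rangle$, with total measure $1/d$, and the subforest of its $s_0$-edges. The associated linkage is tame, by Proposition 2.4. By Claim 1 and Theorem 3.1, it is isomorphic to $E|U_{n+2}$. We can arrange that $U_n$ and $U_{n+1}$ correspond to the $s_i$-edges with $1\le i\le dr_n$ and $1\le i\le dr_{n+1}$. This isomorphism preserves the measure, since the total masses agree.

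On $U_{n+2}\times\{0,1\}$, consider the inclusion of the relations generated by $E$ and by $t$ over $U_n$, respectively over $U_{n+1}$. It is an amplification both of $\mathcal S_n\subset\mathcal S_{n+1}$ and of $\mathcal R_\Lambda\subset\mathcal R_G$, with the given measures. The smaller relation is ergodic, so restrictions of this inclusion to sets of equal measure are isomorphic. Finally, $G$ has infinite index in $\langle s_0,\dots,s_N\rangle$, so it acts as a Bernoulli shift with base $\{0,1\}^{\mathbb N}$. This proves the claim.

Construct a chain $\mathcal S_n'$ for $\mathcal S'$ in the same way, with the same numbers $r_n$. By Claim 2, there is an isomorphism $\theta_1:\mathcal S_1\to\mathcal S_1'$.

*Claim 3. Every isomorphism $\theta_n:\mathcal S_n\to\mathcal S_n'$ is a limit, in the sense of Lemma 4.1, of isomorphisms $\mathcal S_{n+1}\to\mathcal S_{n+1}'$.*

Use partial isomorphisms in $\mathcal S_n$ to write $A=A_0\times\{1,\dots,d\}$, and transport this decomposition by $\theta_n$. All four relations become products with the full relation on $d$ points, and $\theta_n$ becomes $\theta\times\mathrm{id}$. By Claim 2, Lemma 4.1 applies to $\theta$.

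The inverses converge in the same sense, because the metric on the full group is conjugation invariant. Fix countable subsets of $\bigcup_n[\mathcal S_n]$ and $\bigcup_n[\mathcal S_n']$ which generate $\mathcal S$ and $\mathcal S'$. By Claim 3 we can choose the $\theta_n$ successively so that:

- $\theta_n$ and $\theta_n^{-1}$ converge weakly, to an isomorphism of measure spaces $\theta$ and its inverse;
- for $g,g'$ in the two generating sets, the sequences $\theta_ng\theta_n^{-1}$ and $\theta_n^{-1}g'\theta_n$, which eventually lie in $[\mathcal S']$ and $[\mathcal S]$, are Cauchy there.

By completeness, $\theta g\theta^{-1}\in[\mathcal S']$ and $\theta^{-1}g'\theta\in[\mathcal S]$. So $\theta$ is an isomorphism from $\mathcal S$ onto $\mathcal S'$. ∎

*4.3. Proof of the Theorem and the Corollary.* Each $\mathbb F_n$ embeds in $\mathbb F_2$, and a Bernoulli action restricts to a Bernoulli action. So $\mathcal B_n$ is an ergodic subrelation of $\mathcal B_2$, and Theorem 4.2 applies to $\mathcal S$.

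For $c=1$, compare $\mathcal S$ with the orbit relation of one generator. For $c=\infty$, compare it with $\mathcal B_\infty$. For $2\le c<\infty$, compare it with the restriction of $\mathcal B_2$ to a set of measure $1/(c-1)$. For $1<c<2$, compare its restriction to a set of measure $c-1$ with $\mathcal B_2$. The costs agree by 1.1(b). To realize a given $c$, take free generators of a copy of $\mathbb F_\infty$ in $\mathbb F_n$. Keep the first, and restrict the others to sets whose measures sum to $c-1$.

Part (i) of the Corollary follows because a free action of $\mathbb F_k$ has cost $k$. For (ii), note that $L(\mathbb Z\wr\mathbb F_n)=L(\mathcal B_n)$. By [Dy], the subfactors containing the Cartan subalgebra are the algebras $L(\mathcal S)$ with $\mathcal S\subset\mathcal B_n$ ergodic. For (iii), every restriction of $\mathcal B_\infty$ to a set of positive measure has infinite cost, so it is isomorphic to $\mathcal B_\infty$ by Theorem 4.2. ∎

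*4.4. Final remarks.* (i) By [CI, Theorem 1] and Theorem 4.2, an arbitrary subrelation of $\mathcal B_n$ is the direct sum of a hyperfinite relation and countably many relations of the form $\mathcal B_2^t$ or $\mathcal B_\infty$. This applies to the cluster relation, on the space of labels, of any factor of i.i.d. percolation on any Cayley graph of a free group.

(ii) Theorem 3.1 and Proposition 2.4 give a criterion of the kind requested in the first part of Bowen's question. An ergodic p.m.p. relation is stably isomorphic to $\mathcal B_2$ if and only if it is stably isomorphic to the relation generated by $E$ and $t$, for some tame linkage $E$.

(iii) By [Bo2], the Theorem also covers Bernoulli actions of finite free products of infinite amenable groups. We do not know whether cost classifies the ergodic *treeable* subrelations of the Bernoulli relation of an arbitrary group, such as those of [GL]. Our proof uses the freeness of the ambient group to build the finite extension $Y$ in Claim 1 of 4.2.
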